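\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{conj}[prop]{Conjecture}
\newtheorem{q}[prop]{Question}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\fb}{\mathfrak b}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title{On the openness of K-stability: a counterexample in dimension two}
\author{Claude}
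\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

K-stability was introduced by G. Tian \cite{Tian} in 1997 and given its algebraic form by S. K. Donaldson \cite{D02} in 2002. It was designed to detect Calabi's constant scalar curvature K\"ahler (cscK) metrics. It soon acquired a second role, as the condition that should select the members of a moduli space of polarized varieties. For this role it has to be an open condition in families. For Fano varieties this is now a theorem, and for general polarizations it has remained a conjecture. In this note we show that the conjecture is false, already for smooth surfaces with finite automorphism group (Theorem \ref{main}). The same surface shows that K-stability is not determined by the first Chern class of the polarization. Our main estimate involves a quantity resembling the twisted K-energy of X.-X. Chen \cite{Chen}, in algebraic form on a family of curves.

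\subsection{A brief account on the openness problem}

Let $X$ be a complex projective manifold of dimension $n$ and $L$ an ample line bundle. We use ample test configurations $(\cX,\cL)$ as in \cite{BHJ}, so $\cL$ is a $\mathbb Q$-line bundle. For large divisible $k$, write
\[
h(k)=\dim H^0(X,L^k)=a_0k^n+a_1k^{n-1}+\cdots,\qquad w(k)=b_0k^{n+1}+b_1k^n+\cdots,
\]
where $w(k)$ is the total weight on $H^0(\cX_0,\cL_0^k)$. The Donaldson--Futaki invariant is
\begin{equation}\label{DF}
\DF(\cX,\cL)=\frac{2}{a_0}\Big(\frac{a_1}{a_0}\,b_0-b_1\Big).
\end{equation}
The pair $(X,L)$ is \emph{K-semistable} if $\DF\ge0$ for all normal test configurations. It is \emph{K-stable} (resp.\ \emph{K-polystable}) if moreover $\DF=0$ only for trivial (resp.\ product) ones. The following expectation underlies the K-moduli program; see Y. Odaka \cite{Odaka} and Donaldson \cite{D15}.

\begin{conj}[Openness]\label{conj}
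In a smooth projective family with a relatively ample line bundle, the K-stable fibres are parametrized by a Zariski open subset of the base.
\end{conj}

In 1994, LeBrun and Simanca \cite{LS} proved that cscK metrics persist under small deformations when there are no holomorphic vector fields. Odaka \cite{Odaka} and Donaldson \cite{D15} later proved Zariski openness for K\"ahler--Einstein Fano manifolds with discrete automorphism group. The strongest result for Fano varieties is algebraic.

\begin{theo}[Blum--Liu \cite{BL}, Liu--Xu--Zhuang \cite{LXZ}]
K-stability is Zariski open in $\mathbb Q$-Gorenstein families of anticanonically polarized $\mathbb Q$-Fano varieties.
\end{theo}

The same holds for K-semistability \cite{BLX,Xu}. For general polarizations the picture has changed recently. Building on Chen--Cheng \cite{CC} and Boucksom--Jonsson \cite{BJ}, A. Trusiani \cite{Tru} proved the uniform version of the Yau--Tian--Donaldson conjecture. On the other hand, J. Liu \cite{Liu} disproved the original version in higher dimension. His example is governed by an irrational degeneration, a possibility suggested in \cite{ACGT}; see also Tian--Zhang \cite{TZ}. As far as we know, these works leave Conjecture \ref{conj} open.

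\subsection{A new family of polarized surfaces}\label{family}

Fix an elliptic curve $E$, a line bundle $N$ of degree $19$ on $E$, and a \emph{non-split} extension
\begin{equation}\label{ext}
0\longrightarrow\cO_E\stackrel{z}{\longrightarrow}\cV\longrightarrow N\longrightarrow0 .
\end{equation}
Let $Y=\PP(\cV)$ be the ruled surface of rank one quotients, and $H=\cO_Y(1)$. Then $z\in H^0(Y,H)$ vanishes on a section $Z_0$ of the ruling. Fix a set $\Sigma\subset E$ of $48$ distinct points. For each $p\in\Sigma$, blow up the point of $Z_0$ over $p$, and then blow up the point where the exceptional curve meets the strict transform of the fibre. We obtain a smooth surface $\pi:X\to E$. Let $A_p$ be the strict transform of the first exceptional curve and $B_p$ the second exceptional curve. Set
\[
L=12H-\sum_{p\in\Sigma}(4A_p+7B_p),\qquad L_P=L\otimes\pi^*P\quad\text{for }P\in\Pic^0(E).
\]

\begin{theo}\label{main}
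The line bundles $L_P$ are ample, and $X$ has no non-zero holomorphic vector field. Moreover:
\begin{enumerate}
\item If $P$ is not torsion, then $(X,L_P)$ is K-stable.
\item If $P$ is torsion, then $(X,L_P)$ has a normal test configuration with $\DF=0$ which is not a product. In particular it is not K-polystable.
\end{enumerate}
\end{theo}

The Poincar\'e bundle assembles the $L_P$ into a relatively ample line bundle on $X\times\Pic^0(E)\to\Pic^0(E)$. The torsion points are countable and dense, so we get

\begin{cor}
Conjecture \ref{conj} is false. In a smooth family of polarized surfaces over a smooth projective curve, the K-stable locus and the K-polystable locus need not be constructible, nor open in the classical topology.
\end{cor}

\begin{cor}
Neither K-stability nor K-polystability of $(X,L)$ is determined by $X$ and the class $c_1(L)\in H^2(X,\mathbb Z)$.
\end{cor}

J. Stoppa \cite{Stoppa} proved that a polarized manifold with discrete automorphism group and a cscK metric is K-stable. Applied to $P=\cO_E$, this shows that the common class $c_1(L_P)$ contains no cscK metric. As a by-product we obtain

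\begin{cor}
There is a K-stable polarized smooth surface with finite automorphism group which has no cscK metric in its polarization class.
\end{cor}

Every polarized smooth curve is K-polystable and has a cscK metric, so dimension two is the lowest possible for these phenomena.

Let us explain the proof. Filtering sections by their order of vanishing along $Z_0$ cuts the section ring of $X$ into linear systems on $E$. These \emph{slices} are indexed by $u\in[0,12]$, and their degree tends to zero as $u\to0$. The numbers above are chosen so that this filtration has vanishing Futaki invariant. The slice at $u=0$ consists of the sections of the powers of $P$, and the filtration comes from a test configuration only when $P$ is torsion.

The difficulty is to show that no other filtration competes. Chen \cite{Chen00,Chen} splits the K-energy into an entropy and a $J$-functional. His twisted K-energy adds a further positive multiple of a $J$-functional, and he shows that this turns a mere lower bound into coercivity \cite[Theorem 3.4]{Chen}. Here a similar twist is supplied by the geometry. Because $K_X\cdot L=108>0$, each slice contributes to $\DF$ an entropy term plus a \emph{positive} multiple of its $J$-functional. We prove that the entropy terms are non-negative on average. The twisting term then forces a filtration with $\DF=0$ to be constant on every slice, and only a problem about concave functions of one variable remains.

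Several ingredients have a history. The use of a non-torsion line bundle on an elliptic curve to obstruct finite generation goes back to O. Zariski \cite{Zar}. The closest earlier work we know is that of M. Hattori \cite{Hat}, who found J-stable surfaces that are not uniformly J-stable, and singular or logarithmic examples that are K-stable but not uniformly so. Specializing one filtration along another was studied by Codogni--Stoppa \cite{CS}. Concave transforms are due to Witt Nystr\"om \cite{WN} and Boucksom--Chen \cite{BC}, and were applied to K-stability by Sz\'ekelyhidi \cite{Sz}. Our estimate on a slice is modelled on Mumford's treatment of the Chow stability of curves \cite{Mum}, and the summation over slices follows \cite{D02,IS}.

\subsection{Related problems}

K-semistability depends only on the first Chern class \cite{DR,SD}, so every member of our family is K-semistable. Our example therefore does not decide

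\begin{q}
Is K-semistability Zariski open for arbitrary polarizations?
\end{q}

Nor does it say anything against the openness of uniform K-stability, since no member of the family has a cscK metric. The construction also relies on $\Pic^0(X)\ne0$, which leaves

\begin{q}
Does Conjecture \ref{conj} hold for families with $H^1(X,\cO_X)=0$?
\end{q}

\section{Discussions about the surface and its sections}\label{sect2}

Let $Z\subset X$ be the strict transform of $Z_0$, and $F$ a fibre of $\pi$. We have $H=Z+\sum(A_p+B_p)$ and
\[
Z^2=-29,\quad A_p^2=-2,\quad B_p^2=-1,\quad Z\cdot A_p=A_p\cdot B_p=1,\quad Z\cdot B_p=0.
\]
Hence
\begin{equation}\label{eff}
L=12Z+\sum_{p\in\Sigma}(8A_p+5B_p),\qquad L\cdot Z=36,\quad L\cdot A_p=1,\quad L\cdot B_p=3,\quad L\cdot F=12 .
\end{equation}

\begin{prop}\label{ample}
Each $L_P$ is ample, and $\Aut^0(X)$ is trivial.
\end{prop}

\begin{proof}
By (\ref{eff}), $L^2=1536>0$, and $L\cdot C>0$ for every irreducible curve $C$ which meets the preimage of $Z_0$. Suppose $C$ misses this preimage. Its normalization $\tilde C$ is finite over $E$, and $z$ trivializes $H$ on $\tilde C$. So the tautological quotient gives a retraction of $\cO\subset\cV$ after pulling back to $\tilde C$. Its normalized trace splits (\ref{ext}), a contradiction. Nakai's criterion now shows that $L$, and hence $L_P$, is ample.

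The group $\Aut^0(X)$ preserves every negative curve. It therefore descends to $Y$ and preserves $Z_0$. It acts on $E$ by translations fixing $\Sigma$, hence trivially. So a vector field on $X$ is given by a trace-free endomorphism of $\cV$ which preserves $\cO_E$. This endomorphism acts on $\cO_E$ and $N$ by constants $a$ and $-a$. If $a\ne0$, its eigenspaces split (\ref{ext}). If $a=0$, it lies in $\mathrm{Hom}(N,\cO_E)=0$.
\end{proof}

From now on $k$ is a positive even integer. Put $R_k=H^0(X,L_P^k)$ and $\cE_k=\pi_*L_P^k$, a subsheaf of $\mathrm{Sym}^{12k}\cV\otimes P^k$. Complete $z$ to a local frame $z,\zeta$ of $\cV$, and let $x$ be a local coordinate at $p\in\Sigma$. In the coordinates $(x,z/\zeta)$, the valuations $\ord_{A_p}$ and $\ord_{B_p}$ are monomial, with weights $(1,1)$ and $(2,1)$. Thus $\sum_j f_j(x)z^{12k-j}\zeta^j$ belongs to $\cE_k$ near $p$ if and only if, for all $j$,
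\begin{equation}\label{local}
\ord_pf_j\ \ge\ k\,d(j/k),\qquad\text{where}\quad d(u)=\max\Big\{0,\ \frac{u-5}{2},\ u-8\Big\}.
\end{equation}
For $0\le j\le12k$, let $\cE_{k,j}\subset\cE_k$ consist of the sections divisible by $z^{12k-j}$, and put $\cE_{k,-1}=0$. By (\ref{local}),
\[
\cE_{k,j}/\cE_{k,j-1}=M_{k,j}:=P^k\otimes N^j\big(-\lceil k\,d(j/k)\rceil\,\Sigma\big).
\]
Write $\lceil k\,d(j/k)\rceil=k\,d(j/k)+\theta_{k,j}$. Then $\theta_{k,j}=\frac12$ if $j$ is odd and $5k<j<11k$, and $\theta_{k,j}=0$ otherwise. The degree of $M_{k,j}$ is
\begin{equation}\label{degree}
n_{k,j}=k\,v(j/k)-48\,\theta_{k,j},\qquad
v(u)=19u-48\,d(u)=\begin{cases}19u,&0\le u\le5,\\ 120-5u,&5\le u\le11,\\ 384-29u,&11\le u\le12.\end{cases}
\end{equation}
The function $v$ is concave, with values $0,95,65,36$ at $u=0,5,11,12$. In particular $n_{k,j}>0$ for $j\ge1$. One computes
\begin{equation}\label{moments}
\int_0^{12}v\,du=768,\qquad\int_0^{12}u\,v\,du=5120 .
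\end{equation}
There are $3k$ odd integers between $5k$ and $11k$, with average $8k$. The trapezoid rule therefore gives
\begin{align}
\sum_j n_{k,j}&=768k^2+18k-72k=768k^2-54k,\label{sum0}\\
\sum_j j\,n_{k,j}&=5120k^3+216k^2-576k^2+O(k)=\frac{20}{3}\,k\,(768k^2-54k)+O(k).\label{sum1}
\end{align}

Define the \emph{slices}
\[
R_{k,j}=H^0(E,\cE_{k,j})\subset R_k,\qquad W_{k,j}=R_{k,j}/R_{k,j-1}\subset H^0(E,M_{k,j}).
\]
A non-zero $\sigma\in R_k$ has an index $j(\sigma)=12k-\ord_Z\sigma$ and a non-zero leading term in $W_{k,j(\sigma)}$. We may view the leading term as a section of $P^k\otimes N^{j(\sigma)}$. Under multiplication, indices add and leading terms multiply.

\begin{lem}\label{slices}
If $P$ is not torsion, then $W_{k,0}=0$ and $W_{k,j}=H^0(E,M_{k,j})$ has dimension $n_{k,j}$ for all $j$. If $P$ is trivial, then $\sum_j|\dim W_{k,j}-n_{k,j}|\le2$.
\end{lem}

\begin{proof}
For $j\ge1$ we have $H^1(M_{k,j})=0$. So the codimension of $W_{k,j}$ in $H^0(M_{k,j})$ equals $h^1(\cE_{k,j-1})-h^1(\cE_{k,j})$. Now $\cE_{k,0}=P^k$. It has no cohomology in the first case, and $h^0=h^1=1$ in the second.
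\end{proof}

In both cases $a_0=768$ and $a_1=-54$, so (\ref{DF}) reads
\begin{equation}\label{DF2}
768\,\DF=-\frac{9}{64}\,b_0-2b_1 .
\end{equation}

\section{Convexity and Okounkov body pictures}\label{sect3}

In Sections \ref{sect3}--\ref{sect5}, $P$ is not torsion and $(\cX,\cL)$ is a normal test configuration for $(X,L_P)$. Constants may depend on $(\cX,\cL)$, but not on $k$ or $j$.

\subsection{Filtrations and the concave transform}

We recall the dictionary of \cite{WN,BHJ}. Choose an even integer $r$ such that $\cL^r$ is a line bundle whose section ring is generated in degree one over $\C[t]$. \emph{All levels $k$ below are multiples of $r$.} For $0\ne\sigma\in R_k$, let $\lambda(\sigma)$ be the largest integer $a$ such that $t^{-a}\sigma$ extends to a section of $\cL^k$. The subspaces $\cF^aR_k=\{\lambda\ge a\}$, $a\in\mathbb R$, form a filtration with the following properties.
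\begin{enumerate}
\item[(F1)] $\lambda(\sigma\sigma')\ge\lambda(\sigma)+\lambda(\sigma')$ and $|\lambda(\sigma)|\le Ck$.
\item[(F2)] The sum of the jumping numbers of $R_k$ is $w(k)$. For large $k$ it is a polynomial with rational coefficients.
\item[(F3)] The supremum of $\lambda(\sigma)/k$ over all $k$ and $\sigma$ is attained at $k=r$. This follows from generation in degree one.
\item[(F4)] If the jumping numbers divided by $k$ are asymptotically distributed as a Dirac mass, then $(\cX,\cL)$ is trivial.
\end{enumerate}
Adding an integer multiple of $k$ to $\lambda$ does not change $\DF$. So we may assume $k\le\lambda\le Ck$.

Let $\cF^aW_{k,j}$ be the image of $\cF^aR_k\cap R_{k,j}$. This filtration is again multiplicative. Fix a point $q\in E\setminus\Sigma$, and let $\Gamma$ be the semigroup of triples $(k,j,i)$ such that some non-zero element of $W_{k,j}$ vanishes to order exactly $i$ at $q$. Lemma \ref{slices} and Riemann--Roch give, for $1\le j\le12k$,
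\begin{equation}\label{Gamma}
0\le i\le n_{k,j}-2\ \Longrightarrow\ (k,j,i)\in\Gamma\ \Longrightarrow\ 0\le i\le n_{k,j},
\end{equation}
and $\Gamma$ has no element with $j=0$. For $(k,j,i)\in\Gamma$, let $g(k,j,i)$ be the largest $a$ such that $\cF^aW_{k,j}$ contains an element of order $i$ at $q$. The function $g$ is superadditive.

Any two filtrations of a finite dimensional space have a common adapted basis. Hence the numbers $g(k,j,i)$ with $(k,j)$ fixed are the jumping numbers of $W_{k,j}$, and those with $k$ fixed are the jumping numbers of $R_k$.

The points $(j/k,i/k)$ are dense in the polygon
\[
\Delta=\{(u,y):0\le u\le12,\ 0\le y\le v(u)\}.
\]
Let $G$ be the smallest upper semicontinuous concave function on $\Delta$ such that
\begin{equation}\label{gG}
g(k,j,i)\le k\,G(j/k,i/k)\qquad\text{on }\Gamma .
\end{equation}
Then $1\le G\le C$. An upper semicontinuous concave function on a polygon is continuous \cite[Theorem 10.2]{Roc}, so $G$ is continuous on $\Delta$. The next lemma is known \cite{WN,BC}, and its proof is short in our situation.

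\begin{lem}\label{conv}
If $(k,j,i)\in\Gamma$, $k\to\infty$, and $(j/k,i/k)$ tends to an interior point $\xi$ of $\Delta$, then $g(k,j,i)/k\to G(\xi)$. Consequently the jumping numbers divided by $k$ are asymptotically distributed as the values of $G$, and $b_0=\int_\Delta G$.
\end{lem}

\begin{proof}
The upper bound follows from (\ref{gG}). The value $G(\xi)$ is the supremum of $\sum c_a\,g(\gamma_a)/k_a$ over finite convex combinations $(1,\xi)=\sum c_a\gamma_a/k_a$, where $\gamma_a\in\Gamma$ has level $k_a$. Fix such a combination and $\epsilon>0$. Then
\[
(k,j,i)-\sum_a\Big\lfloor\frac{(1-\epsilon)c_ak}{k_a}\Big\rfloor\gamma_a=\epsilon k\big((1,\xi)+o(1)\big),
\]
and this lies in $\Gamma$ for large $k$ by (\ref{Gamma}). Since $g$ is superadditive and non-negative, $\liminf g(k,j,i)/k\ge(1-\epsilon)\sum c_a\,g(\gamma_a)/k_a$. The last assertion follows by dominated convergence.
\end{proof}

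\subsection{The $J$ functional of a slice}

For $u\in[0,12]$ define
\[
s(u)=\max_yG(u,y),\qquad I(u)=\int_0^{v(u)}G(u,y)\,dy,\qquad J(u)=v(u)s(u)-I(u)\ \ge0 .
\]
These functions are continuous, and $s$ is concave. Up to the factor $v(u)$, the numbers $I(u)$ and $J(u)$ are the algebraic versions of the Monge--Amp\`ere energy and of Aubin's functional on the slice at $u$. On a curve, Aubin's functional is Chen's $J_\chi$ with $\chi$ the K\"ahler form itself. Note that $J(u)=0$ exactly when $G(u,\cdot)$ is constant.

\begin{lem}\label{trap}
$\displaystyle\sum_{j=1}^{12k}I(j/k)\le k\int_0^{12}I\,du+\frac12I(12)+O(1/k)$.
\end{lem}

\begin{proof}
Write $I=vf$ with $f(u)=\int_0^1G(u,\eta v(u))\,d\eta$. On each of $[0,5]$, $[5,11]$ and $[11,12]$, the function $v$ is affine and so $f$ is concave. On a cell $[u_0,u_1]=[\frac{j-1}k,\frac jk]$ we bound $f$ from below by its chord and obtain
\[
k\int_{u_0}^{u_1}I\,du\ \ge\ \frac{I(u_0)+I(u_1)}2-\frac16\big(v(u_1)-v(u_0)\big)\big(f(u_1)-f(u_0)\big).
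\]
Sum over the cells and use $I(0)=0$. On each of the three intervals the error terms telescope to $O(1/k)$.
\end{proof}

The variable $u$ enters through the functional
\[
\Lambda(s)=24\int_5^{11}s\,du-\frac9{64}\int_0^{12}v\,s\,du-36\,s(12).
\]

\begin{lem}\label{Lambda}
If $s$ is continuous and concave on $[0,12]$, then $\Lambda(s)\ge0$, with equality only if $s$ is affine.
\end{lem}

\begin{proof}
By (\ref{moments}), $\Lambda(1)=144-108-36=0$ and $\Lambda(u)=1152-720-432=0$. So we may subtract an affine function and assume $s(5)=s(11)=0$. Then $s\ge0$ on $[5,11]$ and $s\le0$ elsewhere. The density of $\Lambda$ is positive on $(5,11)$, because $\frac9{64}v\le\frac9{64}\cdot95<24$. It is negative on $(0,5)$ and $(11,12)$, and the atom at $12$ is negative. Both claims follow.
\end{proof}

\section{Twisted K-energy of the slices}\label{sect4}

In this section we prove the main estimate.

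\begin{theo}\label{ineq}
For every normal test configuration of $(X,L_P)$ with $P$ not torsion,
\[
768\,\DF(\cX,\cL)\ \ge\ \Lambda(s)+\frac9{64}\int_0^{12}J(u)\,du .
\]
\end{theo}

The last term is the twisting term. The entropy terms are the differences $\delta_{k,j}-k^2J(j/k)$, where
\[
\delta_{k,j}=\sum_i\big(k\,s(j/k)-g(k,j,i)\big)\ \ge0
\]
is the level $k$ version of $J$. A single difference may be negative, but their sum is bounded below as follows.

\begin{prop}\label{entropy}
$\displaystyle\sum_{j=1}^{12k-1}\big(\delta_{k,j}-k^2J(j/k)\big)\ge-Ck\log k$.
\end{prop}

Before proving this, we relate $J$ to base points. Let $u\in(0,12)$ be rational and $0\le\tau<s(u)$. Put
\[
\nu(u,\tau)=\big|\{y\in[0,v(u)]:G(u,y)<\tau\}\big|,\qquad\text{so that}\quad J(u)=\int_0^{s(u)}\nu(u,\tau)\,d\tau .
\]
For $p\in E$, let $d_p=d$ if $p\in\Sigma$ and $d_p=0$ otherwise. Define
\[
\beta_p(u,\tau)=\inf\Big\{\frac{\ord_p\sigma}{k}-d_p(u)\ :\ ku\in\mathbb Z,\ \ 0\ne\sigma\in\cF^{k\tau}W_{k,ku}\Big\},
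\]
where $\sigma$ is viewed as a section of $P^k\otimes N^{ku}$. The set is non-empty by Lemma \ref{conv}. We have $0\le\beta_p\le v(u)$ and $\beta_p(u,0)=0$, and $\beta_p$ is non-decreasing in $\tau$.

Taking products $\sigma_1^{m_1}\sigma_2^{m_2}$ shows that $\beta_p$ satisfies the convexity inequality for rational convex combinations of pairs $(u,\tau)$, as long as $u$ stays in an interval where $d_p$ is affine. By monotonicity, $\beta_p(u,\cdot)$ is convex. Also, the function
\[
\tau_p(u)=\sup\{\tau\in[0,s(u)):\beta_p(u,\tau)=0\}
\]
is bounded and concave on $\mathbb Q\cap[5,11]$. Hence
\begin{equation}\label{BV}
\gamma_p:=s-\tau_p\ \ge0\quad\text{has bounded variation on }\mathbb Q\cap[5,11].
\end{equation}

\begin{lem}\label{base}
$\nu(u,\tau)\le\sum_{p\in E}\beta_p(u,\tau)$.
\end{lem}

\begin{proof}
We use only levels $k$ for which $ku$ is an even integer, and write $W_k=W_{k,ku}$ and $M_k=M_{k,ku}$. Then $M_{k+k'}=M_k\otimes M_{k'}$. If $\cF^{k\tau}W_k\ne0$, let $\fb_k$ be its base divisor as a subspace of $H^0(M_k)$. We have $\fb_{mk}\le m\fb_k$ and $\inf_k\mult_p\fb_k/k=\beta_p$.

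Fix one such level $k_0$. At multiples of $k_0$, only the finitely many points of $\fb_{k_0}$ can be base points. So for any $\epsilon>0$, a sufficiently divisible $k$ satisfies
\[
\deg\fb_k\le k\Big(\sum_p\beta_p+\epsilon\Big).
\]
Fix this $k$, and put $U=\cF^{k\tau}W_k$. It is a base point free subspace of $H^0(Q)$, where $Q=M_k(-\fb_k)$.

If $M$ is a line bundle with $\deg M>\deg Q$, then $U\cdot H^0(M)=H^0(M\otimes Q)$. This is clear if $\deg Q=0$. Otherwise two general elements of $U$ give an exact sequence $0\to M\otimes Q^{-1}\to M^{\oplus2}\to M\otimes Q\to0$, and $H^1(M\otimes Q^{-1})=0$. By induction,
\[
U^m\cdot W_{2k}=H^0\big(M_{(m+2)k}(-m\fb_k)\big).
\]
This space lies in $\cF^{mk\tau}W_{(m+2)k}$ and has codimension $m\deg\fb_k$ in $W_{(m+2)k}$. On the other hand, (\ref{Gamma}) and (\ref{gG}) give
\[
\codim\cF^{mk\tau}W_{(m+2)k}\ \ge\ (m+2)k\,\nu\Big(u,\frac{m}{m+2}\,\tau\Big)-O(1).
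\]
Letting $m\to\infty$ yields $\nu(u,\tau)\le\deg\fb_k/k$. Finally let $\epsilon\to0$.
\end{proof}

Now we return to the proposition.

\begin{proof}[Proof of Proposition \ref{entropy}]
Fix $k$ and $0<j<12k$. Write $u=j/k$ and $\theta=\theta_{k,j}$, and drop the argument $u$ from the notation. For $0\le\tau<s$ let $U_\tau=\cF^{k\tau}W_{k,j}$. Then
\[
\delta_{k,j}=k\int_0^s\codim U_\tau\,d\tau .
\]
For $p\in\Sigma$, put $\rho_p(\tau)=\lceil k\beta_p(\tau)-\theta\rceil-k\beta_p(\tau)<1$.

Suppose first that $\dim U_\tau\ge2$, and let $\fb$ be the base divisor of $U_\tau\subset H^0(M_{k,j})$. Then $M_{k,j}(-\fb)$ has positive degree, so $\codim U_\tau\ge\deg\fb$ by Riemann--Roch. The integer $\mult_p\fb$ is at least $k\beta_p$ for $p\notin\Sigma$, and at least $k\beta_p-\theta$ for $p\in\Sigma$. By Lemma \ref{base},
\begin{equation}\label{codim}
\codim U_\tau-k\nu(\tau)-\sum_{p\in\Sigma}\rho_p(\tau)\ \ge\ 0 .
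\end{equation}
Suppose next that $\dim U_\tau\le1$. Then $\codim U_\tau\ge kv-25$, so the left side of (\ref{codim}) is at least $k(v-\nu(\tau))-73$. Since $G(u,\cdot)$ is concave and non-negative, $v-\nu(\tau)\ge v\,(1-\tau/s)$.

Thus the left side of (\ref{codim}) is always at least $-73$, and it can be negative only when $s-\tau<73s/(kv)$. Integrating in $\tau$, we get
\begin{equation}\label{one}
\delta_{k,j}-k^2J(u)\ \ge\ k\sum_{p\in\Sigma}\int_0^s\rho_p\,d\tau-\frac{C}{v(u)} .
\end{equation}

We now estimate the integral of $\rho_p$. For $y\ge0$ let $\phi(y)=|\{\tau\in[0,s):k\beta_p(\tau)>y\}|$. Since $\beta_p$ is convex, non-decreasing and bounded, $\phi$ is convex with compact support. Moreover $\phi(0)=\gamma_p(u)$ and
\[
\int_0^s\rho_p\,d\tau=\sum_{i\ge0}\phi(i+\theta)-\int_0^\infty\phi(y)\,dy .
\]
The trapezoid rule overestimates the integral of a convex function. Applying it with nodes $0,\theta,\theta+1,\theta+2,\dots$ gives
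\[
\int_0^s\rho_p\,d\tau\ \ge\ \frac12\phi(\theta)-\frac\theta2\big(\phi(0)+\phi(\theta)\big)\ \ge\
\begin{cases}\ \ \frac12\gamma_p(u),&\theta=0,\\[2pt] -\frac14\gamma_p(u),&\theta=\frac12 .\end{cases}
\]
So only the odd $j$ between $5k$ and $11k$ can contribute negatively. We pair each of them with $j-1$. The contribution of the pair is at least
\[
\frac12\gamma_p\Big(\frac{j-1}k\Big)-\frac14\gamma_p\Big(\frac jk\Big)\ \ge\ -\frac14\Big|\gamma_p\Big(\frac{j-1}k\Big)-\gamma_p\Big(\frac jk\Big)\Big| .
\]
By (\ref{BV}), the sum over $j$ of the first term on the right of (\ref{one}) is therefore at least $-Ck$. Finally, $\sum_j1/v(j/k)\le Ck\log k$ by (\ref{degree}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{ineq}]
The total weight of $W_{k,j}$ is $k\,s(j/k)\,n_{k,j}-\delta_{k,j}$. For $j=12k$ we use instead (\ref{Gamma}) and (\ref{gG}), which bound it by $k^2I(12)+o(k^2)$. By (\ref{degree}) and Proposition \ref{entropy},
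\[
w(k)\ \le\ k^2\sum_{j=1}^{12k}I(j/k)-24k\sum_{\substack{5k<j<11k\\ j\text{ odd}}}s(j/k)+o(k^2).
\]
The second sum is $\frac k2\int_5^{11}s\,du+o(k)$. By Lemma \ref{trap},
\[
w(k)\ \le\ k^3\int_0^{12}I\,du+k^2\Big(\frac12I(12)-12\int_5^{11}s\,du\Big)+o(k^2).
\]
Lemma \ref{conv} says that $b_0=\int_0^{12}I\,du$. Hence $2b_1\le I(12)-24\int_5^{11}s\,du$. Inserting this in (\ref{DF2}) and using $I=vs-J$, we obtain
\[
768\,\DF\ \ge\ \Lambda(s)+\frac9{64}\int_0^{12}J\,du+J(12).
\]
Since $J(12)\ge0$, the theorem follows.
\end{proof}

\section{K-stability}\label{sect5}

By Theorem \ref{ineq} and Lemma \ref{Lambda}, $\DF\ge0$. Suppose from now on that $\DF(\cX,\cL)=0$. Then $J\equiv0$ and $s$ is affine, that is,
\begin{equation}\label{affine}
G(u,y)=\alpha u+\kappa
\end{equation}
for some real numbers $\alpha,\kappa$. We exclude the two signs of $\alpha$ separately. The first lemma uses that $P$ is not torsion, and the second uses that $L$ is ample.

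\begin{lem}\label{neg}
$\alpha\ge0$.
\end{lem}

\begin{proof}
The maximum of $G$ is the supremum of $g/k$ over $\Gamma$. By (F3) this supremum is attained at some $(r,j,i)\in\Gamma$. By (\ref{gG}), $G$ attains its maximum at $(j/r,i/r)$. Since $W_{r,0}=0$, we have $j>0$. If $\alpha$ were negative, $G$ would attain its maximum only at $u=0$.
\end{proof}

\begin{lem}\label{pos}
$\alpha\le0$.
\end{lem}

\begin{proof}
Suppose $\alpha>0$. We will show that the filtration nearly splits the section ring into pieces of rank one over $\C(E)$, and that this contradicts ampleness.

By (F3), $\max G=12\alpha+\kappa$ is rational. By (F2) and (\ref{moments}), so is $b_0/768=\frac{20}3\alpha+\kappa$. Hence $\alpha$ and $\kappa$ are rational. The equality $\DF=0$ means that
\[
w(k)=\Big(\frac{20}3\alpha+\kappa\Big)k\,h(k)+O(k).
\]
Comparing with (\ref{sum0}) and (\ref{sum1}), we find
\[
\sum_{j,i}\big(\alpha j+\kappa k-g(k,j,i)\big)=O(k).
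\]
The terms are non-negative by (\ref{gG}), and they are rational with bounded denominators. So all but $O(k)$ of them vanish.

Put $S_{k,j}=R_{k,j}\cap\cF^{\alpha j+\kappa k}R_k$. A non-zero section satisfies $\lambda(\sigma)\le\alpha j(\sigma)+\kappa k$ by (\ref{gG}). Since $\alpha>0$, every non-zero element of $S_{k,j}$ has index exactly $j$. Thus $S_{k,j}$ is isomorphic to its image $\cF^{\alpha j+\kappa k}W_{k,j}$, and the sum of the $S_{k,j}$ over $j$ is direct. Moreover,
\begin{equation}\label{S}
S_{k,j}\cdot S_{k',j'}\subset S_{k+k',j+j'},\qquad\sum_j\big(n_{k,j}-\dim S_{k,j}\big)=O(k).
\end{equation}

The ratios $\sigma/\sigma'$, with $\sigma$ and $\sigma'\ne0$ in the same $S_{k,j}$, form a subfield $K\subset\C(X)$. Its non-zero elements have neither a zero nor a pole along $Z$. So restriction to $Z\cong E$ embeds $K$ in $\C(E)$.

We claim that this embedding is onto. By (\ref{S}), for large $k$ some $S_{k,j}$ has dimension $a>n_{k,j}/2+1$. Its leading terms map $E$ onto a non-degenerate curve in $\PP^{a-1}$, whose degree is at least $a-1>n_{k,j}/2$. This map must therefore have degree one, which proves the claim.

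So the inclusion $K\subset\C(X)$ defines a rational map from $X$ to an elliptic curve. Such a map is constant on the general fibre of $\pi$, which is rational. Therefore $K\subset\pi^*\C(E)$. It follows that the restriction of each $S_{k,j}$ to any smooth fibre of $\pi$ has dimension at most one.

Choose $\epsilon>0$ such that $L-2\epsilon F$ is ample. For large $k$, put $m=\lfloor\epsilon k\rfloor$ and $l=\lfloor m/10\rfloor$, and pick distinct smooth fibres $F_1,\dots,F_m$. The class $kL-mF-K_X$ is ample. By Kodaira vanishing, the restriction map
\[
R_k\longrightarrow\bigoplus_{a=1}^mH^0(F_a,L_P^k)
\]
is onto. Each summand has dimension $12k+1$. The image of $U=\bigoplus_{j\ge l}S_{k,j}$ in each summand has dimension at most $12k+1-l$. Hence
\[
\codim_{R_k}U\ \ge\ ml\ \ge\ 10\,l^2 .
\]
On the other hand, (\ref{S}) and $n_{k,j}\le19j$ give
\[
\codim_{R_k}U=\sum_{j<l}n_{k,j}+O(k)\ \le\ \frac{19}2\,l^2+O(k).
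\]
Since $l$ grows linearly in $k$, this is a contradiction.
\end{proof}

Thus $\alpha=0$ and $G$ is constant. By Lemma \ref{conv} and (F4), the test configuration is trivial. In summary, we have proved

\begin{theo}\label{stable}
If $P$ is not torsion, then $(X,L_P)$ is K-stable.
\end{theo}

\section{Twisting by a torsion line bundle}\label{sect6}

It remains to construct the test configuration in part (2) of Theorem \ref{main}. We use the Zariski--Fujita theorem \cite{Fuj}, \cite[Remark 2.1.32]{Laz}: a line bundle on a projective variety whose restriction to its base locus is ample is semiample.

\begin{theo}\label{torsion}
If $P$ is torsion, then $(X,L_P)$ has a normal test configuration with $\DF=0$ which is not a product.
\end{theo}

\begin{proof}
A positive power of $L_P$ equals the same power of $L$, so we may assume that $P$ is trivial. We degenerate (\ref{ext}) to the split extension.

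On $E\times\PP^1$, let $\tilde\cV$ be the subsheaf of the pullback of $\cV$ generated by $z$ and by the sections vanishing along $t=0$. It is a $\C^*$-equivariant vector bundle, with local frame $z,\,t\zeta$ near $t=0$. Its section $z$ vanishes nowhere, and so defines a divisor isomorphic to $E\times\PP^1$ in $\PP(\tilde\cV)$. Perform the blow-ups of Section \ref{family} in this family. We get a smooth equivariant family $\cX'\to\PP^1$, equal to $X\times(\PP^1\setminus\{0\})$ away from $t=0$. It contains divisors $\mathcal Z,\mathcal A_p,\mathcal B_p$, which are smooth families of curves extending $Z,A_p,B_p$. Put
\[
\cL'=12\mathcal Z+\sum_{p\in\Sigma}(8\mathcal A_p+5\mathcal B_p),
\]
and let $\mathcal D$ be the support of this divisor.

By (\ref{eff}), $\cL'$ has degrees $36$, $1$ and $3$ on the fibres of the components of $\mathcal D$ over $\PP^1$. So $\cL'\otimes\cO_{\PP^1}(a)$ is ample on $\mathcal D$ for large $a$. Its base locus is contained in $\mathcal D$. By the Zariski--Fujita theorem, it is semiample. The relative $\mathrm{Proj}$ of the section ring of $\cL'$ over $\mathbb A^1$ is therefore a normal ample test configuration $(\cX,\cL)$ for $(X,L)$.

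Condition (\ref{local}) describes the sections of $\cL'^k$ in the frame $z,\,t\zeta$. Since $z^{12k-j}\zeta^j=t^{-j}z^{12k-j}(t\zeta)^j$, the filtration of $(\cX,\cL)$ is $\lambda(\sigma)=-j(\sigma)$. By Lemma \ref{slices}, (\ref{sum0}) and (\ref{sum1}),
\[
w(k)=-\sum_jj\dim W_{k,j}=-\frac{20}3\,k\,h(k)+O(k),
\]
so $\DF(\cX,\cL)=0$. The jumping numbers divided by $k$ are asymptotically distributed as the values of $-u$ on $\Delta$, so the test configuration is not trivial. As $\Aut^0(X)$ is trivial, it is not a product.
\end{proof}

Proposition \ref{ample}, Theorem \ref{stable} and Theorem \ref{torsion} together prove Theorem \ref{main}.

\end{document}
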